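\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ffi}{\varphi}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Front Speed-up for General Reactions]{Sharp Asymptotics for Pulsating Front Speed-up by Flows for General Reactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ratio of the pulsating front speed and the flow amplitude converges as the amplitude grows, for all periodic incompressible flows and all ignition and positive reactions, and we identify the limit. Convergence also holds for analytic bistable reactions whenever the fronts exist, but it can fail for smooth bistable ones.
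\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the speed of fronts for
\begin{equation}\label{pde}
T_t+Au\cdot\nabla T=\Delta T+f(T)
\end{equation}
on $\R^n$, $n\ge2$, when the amplitude $A\ge1$ is large. The flow satisfies
\begin{equation}\label{flow}
u\in C^{1,\nu}(\T^n),\qquad \nabla\cdot u=0,\qquad \int_{\T^n}u\,dx=0
\end{equation}
for some $\nu>0$, and the reaction $f\in C^{1,\nu}([0,1])$ vanishes at $0$ and $1$. It is of {\it combustion type} if for some $\theta\in[0,1)$,
\begin{equation}\label{comb}
f=0\text{ on }[0,\theta],\qquad f>0\text{ on }(\theta,1),\qquad f\text{ is non-increasing near }1.
\end{equation}
This includes {\it ignition} ($\theta>0$) and {\it positive} ($\theta=0$) reactions, and a positive reaction is {\it KPP} if $f(T)\le f'(0)T$. We call $f$ {\it bistable} if $f'(0),f'(1)<0$ and, for some $\theta\in(0,1)$, we have $f<0$ on $(0,\theta)$ and $f>0$ on $(\theta,1)$.

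Fix a unit vector $e$ and let $\alpha=u\cdot e$. A {\it pulsating front} with speed $c=\ga A$ is a solution $T=U((x\cdot e-ct)/A,x)$ whose profile $U:\R\times\T^n\to[0,1]$ tends uniformly to $1$ as $s\to-\infty$ and to $0$ as $s\to\infty$. Thus
\begin{equation}\label{prof}
(\alpha-\ga)U_s+Au\cdot\nabla U=\nabla_A\cdot\nabla_AU+f(U),\qquad \nabla_A=\nabla+A^{-1}e\,\partial_s,
\end{equation}
with $\nabla$ acting on $x$. All our profiles are non-increasing in $s$. We understand \eqref{prof} in the sense of distributions, which allows $c=0$.

Under \eqref{comb} there is $c^*_e(A)>0$ such that fronts exist exactly for $c=c_e^*(A)$ if $\theta>0$, and exactly for $c\ge c^*_e(A)$ if $\theta=0$ \cite{BH,Xin}. This speed is non-decreasing in $f$. When $\theta=0$, it is the limit as $\delta\to0$ of the speeds for the ignition reactions $f(T)\zeta(T/\delta)$, where $\zeta$ is smooth, vanishes on $[0,1]$, and increases to $1$ on $[1,2]$ \cite{BH}.

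The speed $c^*_e(A)$ grows at most linearly in $A$, and this rate is attained by shear and percolating flows \cite{KR}. The limit of $c^*_e(A)/A$ is known to exist in two situations. The first is that of KPP reactions. With
\[
\I=\{w\in H^1(\T^n;\R)\,|\,u\cdot\nabla w=0\}
\]
the space of first integrals, Zlato\v s \cite{Z1}, building on \cite{B,BHN}, proved
\begin{equation}\label{kpp}
\lim_{A\to\infty}\frac{c_e^*(A)}A=\sup\bigg\{\int_{\T^n}\alpha w^2dx\ \bigg|\ w\in\I,\ \|w\|_2=1,\ \|\nabla w\|_2^2\le f'(0)\bigg\}.
\end{equation}
The proof uses an eigenvalue formula for the speed, which fails for other reactions. The second situation is that of shear flows. These were treated by Hamel and Zlato\v s \cite{HZ} for combustion-type reactions, and recently by Ding, Zhang, and Zhang \cite{DZZ} for bistable ones. For general flows and non-KPP reactions, the closest result we know of determines $c^*_e(A)$ up to a bounded factor in two dimensions \cite{Z2}.

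We remove both restrictions at once. A {\it limit profile} with speed $\ga$ is a function $U\in L^2_{\rm loc}(\R;\I)$ with values in $[0,1]$, non-increasing in $s$, such that for each $w\in\I$,
\begin{equation}\label{lim}
\frac d{ds}\int_{\T^n}(\alpha-\ga)Uw\,dx+\int_{\T^n}\nabla U\cdot\nabla w\,dx=\int_{\T^n}f(U)w\,dx\qquad\text{in }\mathcal D'(\R).
\end{equation}
It is a {\it limit front} if $U(-\infty)=1$ and $U(\infty)=0$, and a {\it steady state} if it does not depend on $s$.

\begin{theorem}\label{T1}
If $u$ and $f$ satisfy \eqref{flow} and \eqref{comb}, then
\[
\ga^*(f)=\lim_{A\to\infty}\frac{c_e^*(A)}A
\]
exists. Limit fronts exist exactly for $\ga=\ga^*(f)$ if $\theta>0$, and exactly for $\ga\ge\ga^*(f)$ if $\theta=0$. We have $\ga^*(f)>0$ if and only if $\int_{\T^n}\alpha w\,dx\ne0$ for some $w\in\I$. Moreover, if $c_0(f)$ is the unique or minimal front speed for $u\equiv0$, then
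\begin{align}
\lim_{M\to0}\frac{\ga^*(Mf)}{\sqrt M}&=c_0(f)\sup_{w\in\I}\frac{\int_{\T^n}\alpha w\,dx}{\|\nabla w\|_2},\label{small}\\
\lim_{M\to\infty}\ga^*(Mf)&=\sup_{w\in\I}\frac{\int_{\T^n}\alpha w^2\,dx}{\|w\|_2^2}.\label{large}
\end{align}
\end{theorem}

{\it Remarks.} 1. Quotients $0/0$ are read as $0$. For KPP reactions $c_0(f)=2\sqrt{f'(0)}$, and \eqref{small} and \eqref{large} reduce to the formulas in \cite[Theorem 1.1]{Z1}.
\smallskip

2. The rescaled profiles and the shear flow case of \eqref{lim} are from \cite{HZ}. There and in \cite{DZZ}, the speed of limit fronts is characterized under a H\"ormander condition, and other shears are reached by approximation. This route is not available for general flows because $\I$ is unstable under perturbations of $u$. We instead compare limit profiles by an integral form of the sliding method of \cite{BN}, which needs neither their continuity nor a strong maximum principle for \eqref{lim}.
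\smallskip

It is natural to expect convergence for bistable reactions as well. This is true for analytic reactions, such as the usual cubic, but not in general.

\begin{theorem}\label{T2}
Let $u$ satisfy \eqref{flow} and let $f'(0),f'(1)<0$. Assume that every totally ordered set of steady states is finite, which holds for all $u$ if $f$ is real analytic on $(0,1)$. Then there is $\ga^*$ such that $c_k/A_k\to\ga^*$ whenever $A_k\to\infty$ and $c_k$ is the speed of a pulsating front at amplitude $A_k$.
\end{theorem}

\begin{theorem}\label{T3}
For each $n\ge4$ there are a $C^\infty$ flow satisfying \eqref{flow}, a $C^\infty$ bistable reaction, and $A_j\to\infty$ such that at amplitude $A_j$ there is a pulsating front in the direction $e_1$ whose speed satisfies $(-1)^jc_j\ge A_j/4$.
\end{theorem}

{\it Remarks.} 1. Theorem \ref{T2} does not assert that fronts exist. Its hypothesis also holds for all shear flows and bistable reactions (see the end of Section \ref{S4}), so it contains the convergence of speeds in \cite{DZZ}.
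\smallskip

2. One reversal of the direction of propagation was found for a shear flow in \cite{DZZ}. In Theorem \ref{T3} there are infinitely many. We do not know whether convergence can fail when $n=2,3$.
\smallskip

Section \ref{S2} collects the tools for \eqref{lim}. Theorems \ref{T1}, \ref{T2}, and \ref{T3} are proved in Sections \ref{S3}, \ref{S4}, and \ref{S5}.

\section{The Limit Problem}\label{S2}

We write $\int$ and $\iint$ for integrals over $\T^n$ and $\R\times\T^n$, and let $K=\max|f'|$. Suprema and infima of functions are essential ones. The space $\I$ is closed in $H^1$ and under composition with Lipschitz functions, and its bounded elements form a dense algebra. For $v\in\I$, we write $-Lv\le g$ if $\int\nabla v\cdot\nabla w\le\int gw$ for all non-negative $w\in\I$, and use $\ge$ and $=$ likewise. Steady states thus solve $-Lq=f(q)$.

If $-Lv\le C_0|v|+g$ (and $G=0$), or if $v\in H^1$ and $-\Delta v+Au\cdot\nabla v\le C_0|v|+g+\nabla\cdot G$, then
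\begin{equation}\label{moser}
\sup v\le C(n,C_0)\big(\|v_+\|_2+\|g\|_{2n}+\|G\|_{2n}\big).
\end{equation}
Indeed, Moser's iteration \cite[Theorem 8.15]{GT} uses only the Sobolev inequality and test functions of the form $\Phi(v)$. These belong to $\I$ in the first case and annihilate the drift term in the second.

\begin{lemma}\label{Leig}
{\rm(i)} If $0\le v\not\equiv0$ and $-Lv\ge-C_0v$ with $C_0\ge0$, then $\inf v>0$.

{\rm(ii)} For $V\in L^\infty(\T^n)$ and $\la\in\R$, the number
\[
\kappa(\la;V)=\max_{w\in\I,\,\|w\|_2=1}\int\big[(\la\alpha+V)w^2-|\nabla w|^2\big]
\]
is a simple eigenvalue of $L+\la\alpha+V$, analytic in $\la$. It has an eigenfunction $\ffi$ with $\|\ffi\|_2=1$ and $0<\inf\ffi\le\sup\ffi<\infty$, and no other eigenvalue has a non-negative eigenfunction.
\end{lemma}

\begin{proof}
(i) Let $y=-\ln(v+\delta)$. Testing with $w/(v+\delta)$, for bounded $0\le w\in\I$, gives $\int(\nabla y\cdot\nabla w+|\nabla y|^2w)\le C_0\int w$. So $\|\nabla y\|_2^2\le C_0$ and $-Ly\le C_0$. On a fixed set of positive measure, $y$ is bounded above uniformly in $\delta$. The Poincar\'e inequality therefore bounds $\|y_+\|_2$, and \eqref{moser} bounds $\sup y$, uniformly in $\delta$.

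(ii) Maximizers exist by Rellich's theorem and are bounded by \eqref{moser}. Their positive and negative parts are multiples of maximizers, so by (i) one of the two vanishes and the other is bounded away from $0$. The rest follows from orthogonality of eigenfunctions and perturbation theory for simple eigenvalues.
\end{proof}

We let $\kappa(\la)=\kappa(\la;0)$, and $\kappa_q(\la)=\kappa(\la;f'(q))$ for a steady state $q$. Since $\int\alpha=0$, there is $\chi\in\I$ with $-L\chi=\alpha$. Then $D=\int\alpha\chi=\|\nabla\chi\|_2^2$ is the square of the supremum in \eqref{small}, and second order perturbation theory gives
\begin{equation}\label{taylor}
\kappa(\la)=D\la^2+O(\la^3)\qquad\text{as }\la\to0.
\end{equation}

\begin{lemma}\label{Lcpt}
{\rm(i)} If $U$ is a limit profile, or a non-increasing solution of \eqref{prof} with values in $[0,1]$, then
\begin{equation}\label{sup}
\|U(s+1)\|_\infty\le C\|U(s-1)\|_{2n}.
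\end{equation}
Here $C$ depends only on $n$ and on bounds for $\|\alpha\|_\infty$, $|\ga|$, and $|f(T)|/T$.

{\rm(ii)} Let $U_k$ be such solutions of \eqref{prof} with data $A_k,\ga_k,f_k,u_k$, where the $u_k$ satisfy \eqref{flow}. If $A_k\to\infty$, $\ga_k\to\ga$, $f_k\to f$ uniformly, and $A_k\|u_k-u\|_\infty\to0$, then a subsequence of $U_k$ converges in $L^2_{\rm loc}$ to a limit profile with speed $\ga$.

{\rm(iii)} A limit profile converges in $L^\infty$ to steady states $U(\pm\infty)$ as $s\to\pm\infty$.
\end{lemma}

\begin{proof}
As in \cite{HZ,DZZ}, we mollify in $s$. Let $\bar U=\rho_\eps*U$, where $\rho_\eps$ is a smooth probability density supported in $(-\eps,\eps)$. Then \eqref{prof} gives, for each $s$,
\[
-\Delta\bar U+Au\cdot\nabla\bar U=\rho_\eps*f(U)-(\alpha-\ga)\bar U_s+A^{-2}\bar U_{ss}+\nabla\cdot(2A^{-1}e\bar U_s),
\]
so $\bar U(s)\in H^1$. For limit profiles, $-L\bar U=\rho_\eps*f(U)-(\alpha-\ga)\bar U_s$.

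(i) Take $\eps=1$. By monotonicity, $\bar U$, $|\bar U_s|$, $|\bar U_{ss}|$, and $|\rho_1*f(U)|$ are at most $CU(s-1)$, while $U(s+1)\le\bar U(s)$. Now apply \eqref{moser}.

(ii) Multiply the mollified equation by $\bar U$ and a cutoff function of $s$, integrate, and let $\eps\to0$. The term containing $Au$ drops out, and we get
\begin{equation}\label{energy}
\int_a^{a+1}\!\!\int|\nabla_AU|^2\le C
\end{equation}
uniformly in $a$ and $A$. The same bound holds for $\nabla U$ when $U$ is a limit profile. Hence $\rho_\eps*U_k$ is bounded in $H^1_{\rm loc}$ for each $\eps$. Monotonicity gives $\|\rho_\eps*U_k-U_k\|_{L^1}\le\eps$. So along a subsequence, $U_k\to U$ in $L^2_{\rm loc}$ and $\nabla_{A_k}U_k\to\nabla U$ weakly in $L^2_{\rm loc}$. Dividing \eqref{prof} by $A_k$ yields $u\cdot\nabla U=0$. If $w\in\I$, then the drift term tested with $w$ equals $-A_k\int U_k(u_k-u)\cdot\nabla w$, which tends to $0$. Testing \eqref{prof} with $w$ times a function of $s$ therefore yields \eqref{lim}.

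(iii) The monotone limits $U(\pm\infty)$ are steady states by \eqref{energy}. The function $W=U-U(\infty)\ge0$ solves \eqref{lim} with $f(U)$ replaced by a function bounded by $KW$. So \eqref{sup} holds for $W$, and $\|W(s)\|_\infty\to0$. The other end is symmetric.
\end{proof}

\begin{lemma}\label{Lcomp}
Let $U,\tilde U$ be limit profiles with speeds $\ga\le\tilde\ga$. Put $Z=(\tilde U-U)_+$, and $V=(f(\tilde U)-f(U))/(\tilde U-U)$ on $\{Z>0\}$.

{\rm(i)} For $\beta\in[\ga,\tilde\ga]$ and bounded $0\le w\in\I$,
\begin{equation}\label{kato}
\frac d{ds}\int(\alpha-\beta)Zw+\int\nabla Z\cdot\nabla w\le\int VZw.
\end{equation}
This also holds, with $\beta=\ga$, if $\tilde U$ is replaced by $q\in\I$ with $0\le q\le1$ and $-Lq\le f(q)$.

{\rm(ii)} If $Z\equiv0$ and $\ga<\tilde\ga$, then $\tilde U(-\infty)\le U(\infty)$.
\end{lemma}

\begin{proof}
(i) Let $Y=\rho_\eps*(\tilde U-U)$. Both profiles are non-increasing, so
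\[
(\alpha-\beta)Y_s-LY\le\rho_\eps*\big(f(\tilde U)-f(U)\big).
\]
Test this with $w\Theta(Y)\in\I$, where $\Theta(y)=\min\{y_+/\delta,1\}$, and discard the non-negative term $\int w\Theta'(Y)|\nabla Y|^2$. Then let $\delta\to0$ and $\eps\to0$. The right-hand side converges to $\int VZw$, because $f(\tilde U)-f(U)$ vanishes where $\tilde U=U$. The proof for $q$ is the same.

(ii) The functions $\tilde U(s-\tilde\ga t,x)$ and $U(s-\ga t,x)$ both solve $W_t+\alpha W_s=LW+f(W)$. Mollify their difference to get $Y$, and test with $e^{-|s|}\Theta(Y)$. As in (i), the function
\[
N(t)=\iint\big(\tilde U(s-\tilde\ga t)-U(s-\ga t)\big)_+e^{-|s|}
\]
satisfies $N'\le(K+\|\alpha\|_\infty)N$. Since $N(0)=0$, we have $N(t)=0$ for $t\ge0$. The claim follows by taking $s=\frac12(\ga+\tilde\ga)t$ and $t\to\infty$.
\end{proof}

Suppose that $Z$ satisfies \eqref{kato} and $\iint Ze^{\la s}<\infty$. Let $w=\ffi$ be the eigenfunction for $\kappa(\la;V_0)$, multiply \eqref{kato} by $e^{\la s}$, and integrate. This gives
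\begin{equation}\label{weight}
\big(\beta\la-\kappa(\la;V_0)\big)\iint Z\ffi e^{\la s}\le\iint(V-V_0)Z\ffi e^{\la s}.
\end{equation}

The last lemma bounds the speed at which an unstable state can be invaded.

\begin{lemma}\label{Llin}
Let $U$ be a limit profile with speed $\ga$ and $q=U(\infty)\ne U(-\infty)$. If $\kappa_q(0)>0$, then $\ga\ge\inf_{\la>0}\kappa_q(\la)/\la$.
\end{lemma}

\begin{proof}
Otherwise there is $\delta>0$ with $\kappa_q(\la)-\ga\la\ge2\delta(1+\la)$ for all $\la\ge0$. Let $W=U-q$ and $V=\int_0^1f'(q+tW)\,dt$. With $\ffi_\la$ the eigenfunction for $\kappa_q(\la)$, the function $J_\la(s)=e^{\la s}\int(\alpha-\ga)W\ffi_\la$ satisfies
\begin{equation}\label{J}
J_\la'=e^{\la s}\int\big(\kappa_q(\la)-\ga\la+V-f'(q)\big)W\ffi_\la.
\end{equation}
Since $V\to f'(q)$ uniformly as $s\to\infty$, there are $s_0$ and $\delta'>0$, independent of $\la\ge0$, such that
\[
J_\la'\ge\delta e^{\la s}\int W\ffi_\la\ge\delta'|J_\la|\qquad\text{for }s\ge s_0.
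\]
Assume that $\|W(s)\|_1=O(e^{-\la s})$ as $s\to\infty$, which is true for $\la=0$. Then $J_\la$ is bounded on $[s_0,\infty)$, so it is non-positive there and $O(e^{-\delta's})$. Integrating the first inequality over $(s,s+1)$ and using monotonicity of $W$ gives $\|W(s)\|_1=O(e^{-(\la+\delta')s})$. By induction, $\|W(s)\|_1$ decays faster than any exponential. Hence $J_\la(\pm\infty)=0$ for all $\la>0$. For large $\la$, the bracket in \eqref{J} is positive on all of $\R\times\T^n$. This forces $W\equiv0$, a contradiction.
\end{proof}

\section{Combustion Front Speed-up}\label{S3}

We now assume \eqref{comb}. Since $f\le2KT(1-T)$, the ratio $c_e^*(A)/A$ is bounded by \eqref{kpp}. Testing with $1$ and $q$ shows that each steady state $q$ is a constant zero of $f$. Let $U$ be a limit profile with end values $a_->a_+$. Testing \eqref{lim} with $1$ and (after mollification) with $U$ gives
\begin{equation}\label{ids}
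\iint f(U)=\ga(a_--a_+),\qquad \iint|\nabla U|^2=\iint f(U)U-\frac\ga2(a_-^2-a_+^2).
\end{equation}
In particular, $0\le\iint|\nabla U|^2\le\ga$. We call a limit front with speed $\ga$ {\it $\la$-steep} if
\[
\la>0,\qquad f'(0)+\kappa(\la)<\ga\la,\qquad \iint Ue^{\la s}<\infty.
\]

\begin{lemma}\label{Lslow}
If there is a $\la$-steep front $\tilde U$ with speed $\tilde\ga$, then each limit profile $U$ with $U(-\infty)=1>U(\infty)$ has speed $\ga\ge\tilde\ga$.
\end{lemma}

\begin{proof}
Assume $\ga<\tilde\ga$. Pick $\eta>0$ with $f'(0)+\kappa(\la)+\eta<\tilde\ga\la$, and $\tau>0$ with $f'\le f'(0)+\eta$ on $[0,\tau]\cup[1-\tau,1]$. By Lemma \ref{Lcpt}(iii), we can translate $U$ so that for each $s$ either $\tilde U(s)\le\tau$ or $U(s)\ge1-\tau$. Then $V\le f'(0)+\eta$ wherever $Z=(\tilde U-U)_+$ is positive. So \eqref{weight} with $\beta=\tilde\ga$ and $V_0=0$ gives $Z\equiv0$. Lemma \ref{Lcomp}(ii) now yields $1\le U(\infty)$, a contradiction.
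\end{proof}

\begin{lemma}\label{Lsteep}
Let $\bar\ga=\limsup_{A\to\infty}c_e^*(A)/A$. If $\la>0$ and $f'(0)+\kappa(\la)<\bar\ga\la$, then there is a $\la$-steep front with speed $\bar\ga$.
\end{lemma}

\begin{proof}
There are $A_k\to\infty$ and ignition reactions $f_k\le f$, converging uniformly to $f$, whose fronts $U_k$ have speeds $\ga_kA_k$ with $\ga_k\to\bar\ga$. (Take $f_k=f$ if $\theta>0$, and cut-offs of $f$ otherwise.) Let $\mu_k$ and $\psi_k>0$, with $\|\psi_k\|_2=1$, be the principal eigenvalue and eigenfunction of
\[
(\nabla+\la e/A_k)^2+A_ku\cdot\nabla+\la\alpha
\]
on $\T^n$. The proof of \cite[Lemma 3.1]{Z1}, applied to $-u$ and $-e$, shows that $\mu_k\to\kappa(\la)$ and that $\psi_k$ converges in $H^1$ to the eigenfunction $\ffi$ for $\kappa(\la)$.

Pick $\eta>0$ with $f'(0)+\kappa(\la)+\eta<\bar\ga\la$, and $\tau\in(0,1)$ with $f(T)\le(f'(0)+\eta)T$ on $[0,\tau]$. Translate $U_k$ so that $\max U_k(0,\cdot)=\tau$. For $\delta>0$, the function $(U_k-\delta)_+$ vanishes for large $s$. It is a subsolution of \eqref{prof} with the last term replaced by $f_k(U_k)$, which also vanishes for large $s$. Testing with $\psi_ke^{\la s}$ and letting $\delta\to0$, we find that $I_k=\iint U_k\psi_ke^{\la s}$ is finite for large $k$, and
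\[
(\ga_k\la-\mu_k)I_k\le\iint f_k(U_k)\psi_ke^{\la s}\le(f'(0)+\eta)I_k+K/\la.
\]
So $I_k$ is bounded. Let $U$ be a limit profile given by Lemma \ref{Lcpt}(ii). Fatou's lemma and $\inf\ffi>0$ yield $\iint Ue^{\la s}<\infty$, so $a_+=0$. By \eqref{sup} we have $\|U_k(-2)\|_{2n}\ge\tau/C$, so $a_->0$. Since $\kappa\ge0$, we have $\bar\ga>0$, and \eqref{ids} shows $f(U)\not\equiv0$. Thus $a_->\theta$, and so $a_-=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take fronts with speeds $c^*_e(A_k)$ along a sequence realizing $\underline\ga=\liminf_{A\to\infty}c^*_e(A)/A$, translated so that $\int U_k(0)=\frac{1+\theta}2$. Lemma \ref{Lcpt} gives a limit profile $U_*$ with speed $\underline\ga$, $a_-=1$, and $a_+\le\theta$. If $\theta=0$, the same argument with speeds $\max\{\ga A_k,c_e^*(A_k)\}$ gives a limit front for each $\ga\ge\underline\ga$.

Let $\ga$ be the speed of any limit profile with $a_-=1>a_+$. Then
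\[
\ga\ge\inf_{\la>0}\frac{f'(0)+\kappa(\la)}\la.
\]
This follows from Lemma \ref{Llin} if $f'(0)>0$, and from \eqref{taylor} and \eqref{ids} if $f'(0)=0$. If $\ga<\bar\ga$, Lemma \ref{Lsteep} therefore provides a steep front with speed $\bar\ga$, contradicting Lemma \ref{Lslow}. So $\ga\ge\bar\ga$. Applying this to $U_*$ shows that the limit $\ga^*$ exists. It also shows that no limit front is slower than $\ga^*$, which completes the description of the speeds when $\theta=0$.

If $\ga^*=0$, then $\nabla U_*$ and $f(U_*)$ vanish by \eqref{ids}. As $U_*$ is not constant, \eqref{lim} forces $\int\alpha w=0$ for all $w\in\I$. Conversely, if the latter holds, then the indicator function of $\{s<0\}$ is a limit front with speed $0$, and so $\ga^*=0$.

Now let $\theta>0$. A limit front with speed $\ga^*$ exists by the last paragraph if $\ga^*=0$, and by \eqref{taylor} and Lemma \ref{Lsteep} otherwise. Let $U$ be any limit front with speed $\ga>0$, and pick $\la>0$ with $\kappa(\la)<\ga\la$. For $0<\delta<\theta$, the constant $\delta$ is a steady state, and \eqref{weight} for $Z=(U-\delta)_+$ gives
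\[
(\ga\la-\kappa(\la))\iint(U-\delta)_+\ffi e^{\la s}\le\iint f(U)\ffi e^{\la s}<\infty.
\]
Letting $\delta\to0$ shows that $U$ is $\la$-steep. Hence $\ga\le\ga^*$ by Lemma \ref{Lslow}, and the speed is unique.

We next prove \eqref{large}. Its right-hand side $b$ bounds $\ga^*(Mf)$ by \eqref{kpp} and comparison with a KPP reaction. Suppose $\ga^*(Mf)\to\ga$ along a sequence $M\to\infty$. Translate the corresponding limit fronts $U_M$ so that $\int U_M(s)$ crosses the level $\frac{1+\theta}2$ at $s=0$. By \eqref{ids}, $\iint|\nabla U_M|^2\le b$ and $\iint f(U_M)\le b/M$. As in Lemma \ref{Lcpt}, a subsequence converges to a non-increasing $U\in L^2_{\rm loc}(\R;\I)$, and $f(U)=0$. An $H^1$ function omitting the values in $(\theta,1)$ is either identically $1$ or at most $\theta$. So $U=1$ for $s<0$ and $U\le\theta$ for $s>0$.

For $0\le w\in\I$, the left-hand side of \eqref{lim} for this $U$ is a non-negative distribution. Its atom at $s=0$ gives
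\[
\int(\ga-\alpha)(1-U(0+))w\ge0.
\]
Take $w=v^2/(1-U(s))$ with bounded $v\in\I$, and let $s\to0+$ along points where $U(s)\in\I$. We get $\int(\ga-\alpha)v^2\ge0$, so $\ga\ge b$.

It remains to prove \eqref{small}, for which we may assume $D>0$. Let $M=\eps^2$ and $c_\eps=\ga^*(\eps^2f)/\eps$. This is bounded as $\eps\to0$ by the KPP case of \eqref{small} \cite{Z1}. Suppose $c_\eps\to c$ along a sequence, let $U_\eps$ be limit fronts with speeds $\eps c_\eps$, and put $Y_\eps(\sigma,x)=U_\eps(\sigma/\eps,x)$. Then $\iint|\nabla Y_\eps|^2\le\eps^2c_\eps$ by \eqref{ids}. Along a subsequence, $Y_\eps$ therefore converges in $L^2_{\rm loc}$ to a non-increasing function $m(\sigma)$, and $\eps^{-1}\int\alpha Y_\eps$ converges weakly in $L^2(\R)$ to some $j$. We have
\[
\eps\frac d{d\sigma}\int(\alpha-\eps c_\eps)Y_\eps w+\int\nabla Y_\eps\cdot\nabla w=\eps^2\int f(Y_\eps)w.
\]
The choices $w=1$ and $w=\chi$ give $j'-cm'=f(m)$ and $Dm'+j=0$, so
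\[
Dm''+cm'+f(m)=0.
\]
We recall two facts from the phase plane analysis of this equation \cite{AW}. First, a non-increasing solution with $m(-\infty)=1>m(\infty)$ exists only if $c\ge c_0(f)\sqrt D$, and $c_0(f)\ge2\sqrt{f'(0)}$. Second, if $c>c_0(f)\sqrt D$ and $f'(0)+D\la^2<c\la$, then any such solution has $\int_\R me^{\la\sigma}d\sigma=\infty$.

Normalizing $U_\eps$ like $U_M$ above, we obtain $c\ge c_0(f)\sqrt D$ from the first fact. Assume the inequality is strict. Pick $\la,\eta>0$ with $f'(0)+D\la^2+\eta<c\la$, and $\tau$ as in Lemma \ref{Lsteep}. By that lemma and \eqref{taylor}, we may choose $U_\eps$ to be $\eps\la$-steep for small $\eps$. Translate it so that $\|U_\eps(s)\|_\infty$ crosses the level $\tau$ at $s=0$. Let $\ffi_\eps$ be the eigenfunction for $\kappa(\eps\la)$, so that $\ffi_\eps\to1$ in $L^2$. Then \eqref{weight} for $Z=U_\eps$ gives
\[
\big(c_\eps\la-\eps^{-2}\kappa(\eps\la)-f'(0)-\eta\big)\iint Y_\eps\ffi_\eps e^{\la\sigma}\le K/\la.
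\]
Hence $\int_\R me^{\la\sigma}d\sigma<\infty$. We have $m\not\equiv0$ by \eqref{sup}, whose constant is uniform in $\eps$. The identity $c\,m(-\infty)=\int_\R f(m)\,d\sigma$ then yields $m(-\infty)=1$. This contradicts the second fact.
\end{proof}

\section{Bistable Fronts}\label{S4}

In this section $f'(0),f'(1)<0$. For small $\delta>0$, the function
\[
\min\big\{1,\ \delta+Ce^{-\sqrt K(x\cdot e-c't)}\big\},\qquad c'=A\|\alpha\|_\infty+2\sqrt K,
\]
is a supersolution of \eqref{pde}. Together with the symmetric subsolution, it shows that all front speeds satisfy $|c|\le c'$. So $c/A$ is bounded.

A front may now split as $A\to\infty$, as noted in \cite{DZZ}. A {\it chain} with speed $\ga$ consists of distinct steady states $0=p_0\le\dots\le p_N=1$ and, for each $i\ge1$, a limit profile with speed $\ga$ which tends to $p_i$ at $-\infty$ and to $p_{i-1}$ at $\infty$. By Lemma \ref{Leig}(i), the difference of two distinct ordered steady states is bounded away from $0$.

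\begin{lemma}\label{Lchain}
Let the $U_k$ in Lemma \ref{Lcpt}(ii) be profiles of fronts. There is a totally ordered set $\Sigma$, consisting of $0$, $1$, and end states of limits of translates of $U_k$, such that if $\Sigma$ is finite, then it is the set of states of a chain with speed $\ga$.
\end{lemma}

\begin{proof}
For rational $\mu\in(0,1)$, let $\int U_k(s)$ cross the level $\mu$ at $s_k^\mu$. Pass to a subsequence along which each $U_k(\cdot+s_k^\mu)$ converges to a limit profile $U^\mu$ and each $s_k^\mu-s_k^{\mu'}$ converges in $[-\infty,\infty]$. Any two of the $U^\mu$ are either translates, or the upper end state of one lies below the lower end state of the other. So $\Sigma=\{0,1\}\cup\{U^\mu(\pm\infty)\}_\mu$ is totally ordered, and none of its elements lies strictly between $U^\mu(\infty)$ and $U^\mu(-\infty)$. If $p_{i-1},p_i$ are consecutive elements and $\int p_{i-1}<\mu<\int p_i$, then $U^\mu$ connects them.
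\end{proof}

\begin{lemma}\label{Lfin}
An infinite totally ordered set of steady states accumulates in $L^\infty$ at a steady state $q$ with $\kappa_q(0)=0$. No such set exists if $f$ is real analytic on $(0,1)$.
\end{lemma}

\begin{proof}
Steady states are bounded in $H^1$, and \eqref{moser} applies to their differences. So they form a compact subset of $L^\infty$. An infinite ordered set contains a strictly monotone sequence $q_k\to q$. Then $|q_k-q|$ is a positive solution of $Lw+V_kw=0$, with $V_k\to f'(q)$ uniformly. Thus $\kappa(0;V_k)=0$, and so $\kappa_q(0)=0$.

Let $f$ be analytic. The non-isolated steady states with $\kappa_q(0)=0$ form a compact set. Suppose it is non-empty, and pick $q$ in it with maximal $\int q$. Then $q\ne0,1$, so $0<\inf q\le\sup q<1$.

The operator $G=(1-L)^{-1}$ is bounded from $L^{2n}$ to $L^\infty$ by \eqref{moser}, and compact from $L^\infty$ to $L^{2n}$. Steady states near $q$ are the zeros of the analytic map $p\mapsto p-G(p+f(p))$ on $L^\infty$. Its derivative at $q$ is the identity minus an operator with compact square, so it is Fredholm of index $0$. The kernel is spanned by the eigenfunction $\ffi$ for $\kappa_q(0)$. By the Lyapunov--Schmidt reduction, the zeros near $q$ lie on an analytic curve $q(t)=q+t\ffi+O(t^2)$ and correspond to the zeros of a scalar analytic function of $t$.

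Since $q$ is not isolated, this function vanishes identically. For small $t>0$, the derivative $q'(t)$ is then a positive solution of the equation linearized at the steady state $q(t)$. So $\kappa_{q(t)}(0)=0$ and $\int q(t)>\int q$, contradicting the choice of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By the two lemmas, it suffices to show that there cannot be two chains with speeds $\ga<\tilde\ga$. Assume there are, and call a steady state {\it common} if it belongs to both. Pick $\beta\in(\ga,\tilde\ga)$ different from $\kappa_q'(0)$ for all common $q$. We say that $q$ has {\it type} $\pm$ if $\kappa_q(\la)<\beta\la$ for some $\la$ with $\pm\la>0$.

If $\kappa_q(0)<0$, then $q$ has both types, and this covers $q=0,1$. If $q$ is common and $\kappa_q(0)=0$, then it has one type by the choice of $\beta$. If $q$ is common and $\kappa_q(0)>0$, then Lemma \ref{Llin} applied to the slower chain shows that it has type $+$. Let $q_+$ be the smallest non-zero common state of type $+$, and let $q_-$ be the preceding common state. Then $q_-$ has type $-$.

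Let $\tilde U$ be the profile of the faster chain with $\tilde U(\infty)=q_-$, and let $r=\tilde U(-\infty)\le q_+$. Let $p$ be the smallest state of the slower chain with $p\ge r$. Let $U$ be the profile of that chain with $U(-\infty)=p$, and let $p'=U(\infty)$. Then $p'\ge q_-$ and $p'\not\ge r$. Also, $p=r$ is only possible if $r=q_+$.

Fix a small $\tau>0$. Translate the profiles so that $\tilde U\le q_-+\tau$ for $s\ge0$ and $U\ge p-\tau$ for $s\le1$, and let $Z=(\tilde U-U)_+$. Since $\inf(p-q_-)>0$, we have $Z=0$ for $s\in(0,1)$. So the restrictions of $Z$ to $s<0$ and to $s>1$, extended by $0$, each satisfy \eqref{kato}.

For $s<0$ we have $\tilde U\le r$ and $U\ge p-\tau$. If $p\ne r$, this gives $Z=0$ there. If $p=r=q_+$, then both profiles lie in $[q_+-\tau,q_+]$ wherever $Z>0$, so $V$ is uniformly close to $f'(q_+)$ there. We apply \eqref{weight} with $V_0=f'(q_+)$ and $\la>0$ from the definition of type $+$, and again get $Z=0$.

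For $s>1$ we have $\tilde U\le q_-+\tau$ and $U\ge p'$. If $p'\ne q_-$, this gives $Z=0$ there. Otherwise we apply \eqref{weight} in the same way, with $V_0=f'(q_-)$ and $\la<0$ from the definition of type $-$.

Thus $Z\equiv0$, and Lemma \ref{Lcomp}(ii) yields $r\le p'$, a contradiction.
\end{proof}

Finally, consider a shear flow $u=(u_1(x_2,\dots,x_n),0,\dots,0)$ and a bistable $f$. Let $q$ be a steady state with $\kappa_q(0)=0$. Since $\I$ is invariant under translations in $x_1$, the derivative $\partial_1q$ is a mean-zero solution of the linearized equation, and so it vanishes. Then $\Delta q+f(q)=0$, and the other derivatives vanish for the same reason. Hence $q=\theta$. But $\int f(p)=0$ shows that the only steady states $p$ comparable with $\theta$ are $0,\theta,1$. By the proof of Lemma \ref{Lfin}, the hypothesis of Theorem \ref{T2} holds.

\section{Failure of Convergence}\label{S5}

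We now prove Theorem \ref{T3}. The construction is suggested by the slow motion of interfaces for balanced reactions \cite{CP}. An interface in the cross-section of the flow is weakly attracted by two well-mixed regions. Arbitrarily small changes of the flow decide which attraction is stronger, and this determines the direction of the front.

It suffices to take $n=4$. We use the period $2\ell$ in all variables, since rescaling it to $1$ multiplies $f$ by a constant and preserves $c/A$. We write $x=(x_1,y)$ and $y=(h,z)$, with $z$ in a two-dimensional torus. The word {\it even} refers to the reflection $h\mapsto-h$.

Let $\delta=\frac1{10}$, and fix a smooth bistable $f$ with
\[
f(1-T)=-f(T),\qquad f(T)=-T\text{ on }[0,\delta],\qquad -1\le f'\le\tfrac12,\qquad f'(\tfrac12)>0.
\]
Let $Q$ be the solution of $Q''+f(Q)=0$ decreasing from $1$ to $0$ with $Q(1)=1-\delta$. Then $Q'(1)=-\delta$, and $Q'=-Q$ wherever $Q\le\delta$. Fix $\ell>4$ with $Q(\ell/4)<\delta$. Also fix a smooth even $2\ell$-periodic function $\alpha(h)$ with
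\[
|\alpha|\le1,\qquad \alpha=1\text{ on }[0,\ell/4],\qquad \alpha(\ell-h)=-\alpha(h).
\]
A flow $u=(\alpha(h),v(y))$ is {\it admissible} if $v$ is smooth, incompressible, mean-zero, and invariant under the reflection.

\begin{lemma}\label{Lerg}
For each slab $\{h_1<h<h_2\}$ there is a smooth incompressible mean-zero field $v(y)$ which vanishes outside the slab and whose $H^1$ first integrals are constant on it.
\end{lemma}

\begin{proof}
Anosov \cite{An} proved that each compact connected manifold of dimension at least three carries a $C^\infty$ flow which preserves a given smooth volume and is ergodic. Let $X$ generate such a flow on $S^3\subset\mathbb C^2$. The complement of two circles in $S^3$ is parametrized by
\[
(\sqrt t\,e^{2\pi iz_1},\sqrt{1-t}\,e^{2\pi iz_2}),\qquad (t,z)\in(0,1)\times\T^2,
\]
and the volume is a multiple of $dt\,dz$. Let $t(h)$ be a diffeomorphism of $(0,1)$ equal to $e^{-2/h}$ near $0$ and to $1-e^{-2/(1-h)}$ near $1$. Define
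\[
b(h,z)=\big(X^t(t(h),z),\ t'(h)X^z(t(h),z)\big).
\]
This is a divergence-free multiple of the pull-back of $X$. Near $h=0$, put $r=\sqrt t=e^{-1/h}$. Then $X^t$ and $r^2X^z$ are $r$ times smooth functions of $(r,z)$, and $t'=2h^{-2}r^2$. So $b$ vanishes to infinite order at $h=0$, and likewise at $h=1$.

Almost every orbit of $X$ misses the two circles. An $H^1$ first integral of $b$ therefore defines an almost everywhere invariant function on $S^3$, and so it is constant. Now place linearly rescaled copies of $b$ and $-b$ on the two halves of the slab. The mean is then zero, and the two constants agree because the first integral is in $H^1$.
\end{proof}

For $M_\pm\in(0,1)$, we say that an admissible flow {\it has caps} $(M_-,M_+)$ if $v$ vanishes outside the slabs $\{|h|\le M_-\}$ and $\{|h-\ell|\le M_+\}$, and its $H^1$ first integrals are constant on each of them. Such flows exist by Lemma \ref{Lerg}. Moreover, either of $M_\pm$ can be increased to any value below $1$ by an arbitrarily small perturbation in $C^\infty$. Indeed, we can add a small multiple of the field from the lemma on the new slab, together with its mirror image.

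The next lemma is the construction of Berestycki and Nirenberg \cite{BN} (see also \cite{FZ}). We include the proof because of the transverse drift and the symmetry.

\begin{lemma}\label{Lex}
Let $u$ be admissible and $\mathcal L=\Delta_y-Av\cdot\nabla_y$. Assume that $\mathcal L+f'(q)$ has a positive principal eigenvalue for each even solution $q(y)\in(0,1)$ of $\mathcal Lq+f(q)=0$. Then \eqref{pde} has a front $U(x_1-ct,y)$, with $U$ even in $h$ and non-increasing in its first argument.
\end{lemma}

\begin{proof}
Consider
\[
U_{\xi\xi}+(c-A\alpha)U_\xi+\mathcal LU+f(U)=0\ \text{ for }|\xi|<R,\qquad U(-R)=1,\quad U(R)=0.
\]
Sub- and supersolutions and the sliding method give a unique solution with values in $[0,1]$. It decreases in $\xi$, depends continuously on $c$, and is even by uniqueness. We have $U\le e^{-(\xi+R)}$ if $c\ge A+2$, and $1-U\le e^{\xi-R}$ if $c\le-A-2$. So for large $R$ there is $c_R\in[-A-2,A+2]$ whose solution $U_R$ has mean $\frac12$ at $\xi=0$. Along a sequence $R\to\infty$, we have $c_R\to c$, and $U_R$ converges to a monotone solution on the whole cylinder.

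If this solution is not a front, then one of its end states is an even solution $q\in(0,1)$ of $\mathcal Lq+f(q)=0$. There are then $\xi_R$ with $R-|\xi_R|\to\infty$ such that $U_R(\cdot+\xi_R)\to q$ locally uniformly. Let $k(\la)$ be the principal eigenvalue of $\mathcal L+f'(q)+\la A\alpha+\la^2$. It is convex in $\la$, and $k(0)>0$.

For small $\eta>0$, choose $a_R<\xi_R$ with $\max_y(U_R(a_R,y)-q)=\eta$. Then $\xi_R-a_R\to\infty$, and a subsequence of $U_R(\cdot+a_R)-q$ converges on $\xi\ge0$ to a non-increasing $W$. We have $\max_yW(0,y)=\eta$, and $W>0$ for $\xi>0$ by the strong maximum principle. Since $k(0)>0$, no other stationary solution lies between $q$ and $q+\eta$, and so $W(\infty)=0$.

By the Harnack inequality, $\la=\liminf_{\xi\to\infty}\min_y(-W_\xi/W)\ge0$ is finite. Normalized translates of $W$ along a sequence realizing $\la$ converge to a positive solution $W_\infty$ of the equation linearized at $q$. The function $-\partial_\xi W_\infty-\la W_\infty$ is a non-negative solution with a zero, so it vanishes. Thus $W_\infty=e^{-\la\xi}\phi(y)$ and $k(\la)=c\la$.

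The same argument for $q-U_R$ to the right of $\xi_R$ gives $\la'\le0$ with $k(\la')=c\la'$. Convexity now yields $k(0)\le0$, a contradiction.
\end{proof}

\begin{lemma}\label{Lkey}
Given $M_+\in(0,1)$, the following holds for all $M_-<1$ close enough to $1$. If $u$ has caps $(M_-,M_+)$ and $A$ is large enough (depending on $u$), then each admissible flow within $A^{-2}$ of $u$ in $L^\infty$ has, at amplitude $A$, a front with speed at least $A/4$.
\end{lemma}

\begin{proof}
The $x_1$-independent elements of $\I$ form the space $\J$ of $H^1$ functions of $y$ which are constant on each cap. Averaging in $x_1$ maps $\I$ to $\J$, so equations for functions in $\J$ need only be tested against $\J$. Put $h_-=M_-$ and $h_+=\ell-M_+$.

{\it Step 1. Each even steady state $q\in\J$ other than $0$ and $1$ has $\kappa_q(0)>0$.} The space $\J$ is invariant under translations in $z$. Difference quotients show that $\partial_{z_i}q\in\J$ is a mean-zero solution of the linearized equation. If it is non-zero, then $0$ is a non-principal eigenvalue and we are done. So let $q=q(h)$. The equation then reads
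\begin{equation}\label{ode}
q''+f(q)=0\ \text{ on }(h_-,h_+),\qquad \pm q'(h_\pm)=M_\pm f(q(h_\pm)).
\end{equation}
If $q'(h_-)=0$, then $f(q(h_-))=0$, so $q\equiv\frac12$ and $\kappa_q(0)=f'(\frac12)>0$. Otherwise we use the test function of Casten and Holland \cite{CH}. Let $w=q'$ on $[h_-,h_+]$, extended by constants to $[0,\ell]$ and then evenly. Integration by parts and \eqref{ode} give
\[
\int_0^\ell\big(f'(q)w^2-w'^2\big)dh=\sum_\pm\Big(\frac1{M_\pm}+M_\pm f'(q(h_\pm))\Big)w(h_\pm)^2.
\]
This is positive because $f'\ge-1$ and $M_\pm<1$.

{\it Step 2. Existence of fronts.} Let $A_k\to\infty$, and let $u_k=(\alpha,v_k)$ be admissible with $\|u_k-u\|_\infty\le A_k^{-2}$. We claim that Lemma \ref{Lex} applies for large $k$. If not, then along a subsequence there are even stationary solutions $q_k\in(0,1)$ with principal eigenvalues $\mu_k\le0$ and eigenfunctions $\phi_k>0$. By Lemma \ref{Lcpt}(ii), we may assume that $q_k$ converges in $L^2$ to an even steady state $q\in\J$. We have $q\ne0,1$, since otherwise \eqref{moser} would make the convergence uniform, contradicting $\int f(q_k)=0$.

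Following \cite{BHN}, multiply the eigenvalue equation by $w^2/\phi_k$, with bounded $w\in\J$. The case $w=1$ shows that $\|\nabla\ln\phi_k\|_2$ is bounded. In general we get
\[
0\ge\int\big(f'(q_k)w^2-|\nabla w|^2\big)-A_k\int w^2(v_k-v)\cdot\nabla\ln\phi_k,
\]
and the last term tends to $0$. The eigenfunction for $\kappa_q(0)$ is bounded, and belongs to $\J$ by simplicity. Taking it as $w$ gives $\kappa_q(0)\le0$, contradicting Step 1.

{\it Step 3. A subsolution.} Let $\underline q$ solve $\underline q''+f(\underline q)=0$ on $[h_-,h_+]$ with
\[
\underline q(h_-)=1-\delta,\qquad \underline q'(h_-)=-M_-\delta,
\]
and extend it like $w$ in Step 1. It satisfies the boundary condition in \eqref{ode} at $h_-$. As $M_-\to1$, the solution of this initial value problem converges to $Q$ in $C^1$ on bounded intervals. Moreover,
\[
Q'(h_+)=-Q(h_+)<-M_+Q(h_+)=M_+f(Q(h_+)).
\]
So for $M_-$ close to $1$ we have $0<\underline q<1$, $\underline q<\delta$ on $[\ell/4,\ell]$, and $\underline q'(h_+)<M_+f(\underline q(h_+))$. Thus $-L\underline q\le f(\underline q)$, the function $\underline q$ is not a steady state, and $\underline q<\delta$ wherever $\alpha<1$.

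{\it Step 4. The speed.} Let $c_k$ be the speeds of the fronts from Step 2. It suffices to show that each limit point $\ga$ of $c_k/A_k$ is at least $\frac13$. The set $\Sigma$ from Lemma \ref{Lchain} consists of even elements of $\J$. By Step 1 and Lemma \ref{Lfin} it is finite, so we obtain a chain with speed $\ga$.

Let $p_i$ be the smallest state of the chain with $p_i\ge\underline q$, and let $U$ be the profile connecting $p_i$ to $p_{i-1}$. Lemma \ref{Leig}(i) gives $\inf(p_i-\underline q)>0$. Hence $Z=(\underline q-U)_+$ vanishes for all sufficiently negative $s$. Also $Z\not\equiv0$, because $p_{i-1}\not\ge\underline q$. We use \eqref{weight} with $\la=-\frac34$ and $V_0=-\la\alpha$, for which $\kappa(\la;V_0)=0$ and $\ffi$ is constant. This gives
\[
\iint\big(V-\tfrac34\alpha+\tfrac34\ga\big)Ze^{-3s/4}\ge0.
\]
Where $\alpha=1$, we have $V\le\frac12$. Where $\alpha<1$ and $Z>0$, we have $0\le U<\underline q<\delta$ and so $V=-1$. In both cases $V-\frac34\alpha\le-\frac14$. Therefore $\ga\ge\frac13$.
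\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The change $(T,x_1,h)\mapsto(1-T,-x_1,\ell-h)$ preserves $f$ and admissibility, exchanges the caps, and reverses speeds. So Lemma \ref{Lkey} also holds with $M_-$ and $M_+$ exchanged and with speeds at most $-A/4$.

Start with $A_0=1$ and a flow $u_0$ with caps $(\frac12,\frac12)$. Given $u_{j-1}$ and $A_{j-1}$, we obtain $u_j$ by increasing $M_-$ if $j$ is even, and $M_+$ if $j$ is odd, so much that the corresponding version of Lemma \ref{Lkey} applies. We do this with
\[
\|u_j-u_{j-1}\|_{C^j}\le2^{-j}A_{j-1}^{-2},
\]
and then choose $A_j\ge A_{j-1}+1$ large enough for the lemma and $u_j$. The limit $u$ of the $u_j$ is smooth and admissible, and $\|u-u_j\|_\infty\le A_j^{-2}$ for each $j$. Hence $u$ has a front with $(-1)^jc_j\ge A_j/4$ at each amplitude $A_j$, $j\ge1$.
\end{proof}

\end{document}
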